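\documentclass[leqno,11pt,oneside]{amsart}

\usepackage[english]{babel}
\usepackage{enumitem}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem*{theorem*}{Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{ddef}[teo]{Definition}
\newtheorem{example}[teo]{Example}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\newtheorem*{teorA}{Theorem A}
\newtheorem*{teorB}{Theorem B}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pe}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\dr}{\partial}
\newcommand{\db}{\bar{\partial}}
\newcommand{\BB}{{\rm BB}}

\begin{document}

\title{Smooth equivalence of singular holomorphic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
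Let $\F$ and $\G$ be germs of singular holomorphic foliations at $(\C^{2},0)$. We prove that, if a $C^{\infty}$ diffeomorphism takes $\F$ to $\G$, then $\G$ is formally equivalent to $\F$ or to its complex conjugate. In particular, $\F$ and $\G$ are equisingular, with no hypothesis on their saddle-nodes. Formal equivalence also holds for vector fields with isolated singularities in any dimension. If $\F$ has no non-constant continuous first integral, then a diffeomorphism of class $C^{2\mu}$, where $\mu$ is the Milnor number, already yields a holomorphic equivalence. The degree of smoothness cannot be chosen independently of $\mu$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{$C^{k}$ equivalence} between two germs of singular holomorphic foliations is a germ of real $C^{k}$ diffeomorphism sending leaves to leaves. Since such a map need not respect the complex structure, it is not clear which holomorphic invariants it preserves. The basic one, at $(\C^{2},0)$, is the reduction of singularities. C. Camacho, A. Lins Neto and P. Sad \cite{CLS84} proved that its combinatorial type is a topological invariant for non-dicritical foliations whose reduction has no saddle-nodes. Saddle-nodes are an obstacle because they carry divergent separatrices, or hide separatrices inside the exceptional divisor.

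This has led to the study of more regular equivalences. R. Rosas showed that the algebraic multiplicity is invariant by $C^{1}$ equivalences \cite{Ros10} and, in dimension two, by bi-Lipschitz ones \cite{Ros16}. R. Mol and R. Rosas \cite{MR19} proved that a $C^{\infty}$ equivalence matches the formal separatrices of the two foliations. They deduced equisingularity for foliations of \emph{second type}, those having no saddle-node whose weak separatrix lies in the divisor. Later, Rosas \cite{Ros22} proved that the Camacho--Sad indices are differentiable invariants, and that the Baum--Bott index is one for some classes of foliations. To our knowledge, the $C^{\infty}$ invariance of the reduction of singularities and of the Baum--Bott index has remained open for general foliations.

We settle both questions by showing that every formal invariant is a $C^{\infty}$ invariant, up to complex conjugation. For most foliations, the same is true of every holomorphic invariant. Let $\F^{\vee}$ denote the image of $\F$ by the conjugation $J: z \mapsto \bar{z}$.

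\begin{theorem*}
Let $\F$ and $\G$ be germs of singular holomorphic foliations at $(\C^{2},0)$, and let $\mu$ be the Milnor number of $\F$.
\begin{enumerate}[label=\roman*)]
\item If $\F$ and $\G$ are $C^{\infty}$ equivalent, then $\G$ is formally equivalent to $\F$ or to $\F^{\vee}$.
\item If $\F$ and $\G$ are $C^{2\mu}$ equivalent and $\F$ has no non-constant continuous first integral, then $\G$ is holomorphically equivalent to $\F$ or to $\F^{\vee}$.
\end{enumerate}
\end{theorem*}

The hypothesis on first integrals is mild. It holds for all dicritical foliations, and for all foliations whose reduction has a saddle-node or a singularity with eigenvalue ratio outside $\R_{<0}$ (Proposition \ref{prop-first-integral}). For foliations on $\Pe^{2}_{\C}$ it can be dropped altogether (Corollary \ref{cor-projective}). Example \ref{ex-sharp} shows that $2\mu$ cannot be replaced by a constant. We do not decide whether $C^{\infty}$ equivalence implies holomorphic equivalence for germs having a continuous first integral. Nor do we treat the topological version of the equisingularity problem.

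The two parts of the theorem are proved as Theorems A and B. Theorem A holds in every dimension. It has a version in finite smoothness, from which we get the invariance of the reduction of singularities and of the Baum--Bott index (Corollaries \ref{cor-equisingular} and \ref{cor-BB}).

Our use of complexification resembles the method used by E. Cabrera and R. Mol \cite{CM19}, after J.-J. Risler \cite{Ris01}, to find separatrices of real vector fields. There, one complexifies a real object, lets the conjugation act on the result, and asks which pieces are fixed and which are exchanged. We consider the real foliation by surfaces that underlies $\F$. Its complexification is $\F \times \F^{\vee}$, whose singular set has two components, exchanged by the conjugation. The complexified Taylor series of a smooth equivalence either preserves or swaps these components, and its restriction to one of them is the desired formal equivalence. A product decomposition of this kind was used by R. Ephraim \cite{Eph76} for $C^{\infty}$ equivalences of analytic sets.

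Two further ingredients give Theorem B. The first is that the transversal dilatation of an equivalence is a continuous first integral. Arguments of this type are classical in the rigidity theory of foliations (see \cite[\S 28]{IY08}). The second is that the remaining defect of holomorphy, which is tangent to the leaves, is removed by a linear $\db$-equation for the time of the flow. This is close in spirit to the theory of unfoldings of J.-F. Mattei \cite{Mat91}.

\section{Basic definitions and notation}
\label{section-definitions}

Throughout the text $n \geq 2$, and $\F$, $\G$ are the foliations at $(\C^{n},0)$ defined by germs of holomorphic vector fields
\[ X = \sum_{i=1}^{n} P_{i}\,\frac{\dr}{\dr z_{i}}, \qquad Y = \sum_{i=1}^{n} Q_{i}\,\frac{\dr}{\dr z_{i}}, \]
each having an isolated singularity at the origin. We denote by $\m$ the maximal ideal of $\C[[z]]$. The \emph{order} $\nu(\F)$ is the least order of the $P_{i}$, and the \emph{Milnor number} $\mu = \mu(\F)$ is the dimension of $\C[[z]]/(P_{1},\ldots,P_{n})$. We have $\m^{\mu} \subset (P_{1},\ldots,P_{n})$, and therefore
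\begin{equation}
\label{eq-loj}
\nu(\F) \leq \mu \qquad \text{and} \qquad |X(z)| \geq C|z|^{\mu} \ \text{ near } 0, \text{ for some } C>0.
\end{equation}
For $f \in \C[[z]]$, let $f^{\vee}$ be the series with conjugate coefficients. The foliation $\F^{\vee}$ is defined by $\sum P_{i}^{\vee}\,\dr/\dr z_{i}$, and $J$ sends the leaves of $\F^{\vee}$ to those of $\F$.

\begin{ddef}
{\rm
A \emph{$C^{k}$ equivalence} from $\F$ to $\G$, where $1 \leq k \leq \infty$, is a germ of $C^{k}$ diffeomorphism $\Phi:(\C^{n},0) \to (\C^{n},0)$ sending leaves of $\F$ to leaves of $\G$. A \emph{formal equivalence} is an invertible $\alpha \in \m\,\C[[z]]^{n}$ such that $D\alpha \cdot X = a \, (Y \circ \alpha)$ for some unit $a \in \C[[z]]$. It is a \emph{holomorphic equivalence} if $\alpha$ converges.
}\end{ddef}

The Milnor number is a topological invariant \cite{CLS84}. Thus $\mu$ will stand for the common Milnor number of two equivalent foliations.

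When $n=2$, the foliation $\F$ has a \emph{reduction of singularities} $\sigma:(\tilde{M},\D) \to (\C^{2},0)$, given by a finite sequence of blow-ups \cite{Sei68}. We take the minimal one having at least one blow-up. Each component of $\D$ is either invariant or \emph{dicritical}, that is, everywhere transversal to $\sigma^{*}\F$. Each singularity of $\sigma^{*}\F$ either has two non-zero eigenvalues with ratio outside $\mathbb{Q}_{>0}$, or is a \emph{saddle-node}, with exactly one non-zero eigenvalue. A saddle-node is defined, in suitable holomorphic coordinates, by a vector field in Dulac's form
\begin{equation}
\label{eq-dulac}
x^{p+1}\frac{\dr}{\dr x} + \bigl(y + x\,h(x,y)\bigr)\frac{\dr}{\dr y}, \qquad p \geq 1
\end{equation}
(see \cite{MR82}), and $p+1$ is its \emph{weak index}. It is \emph{tangent} if its weak separatrix lies in $\D$. Two foliations are \emph{equisingular} if their reductions have the same weighted dual tree, the same dicritical components, and the same number of singularities on corresponding components.

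Let us describe the complexification. Set $R = \C[[z,w]]$, where $w = (w_{1},\ldots,w_{n})$, and let $\M$ be its maximal ideal. A function of class $C^{k}$ at $(\C^{n},0)$ has a Taylor polynomial of degree $k$ in $z$ and $\bar{z}$, or a Taylor series if $k=\infty$. Replacing $\bar{z}$ by $w$, we view it as an element of $R$. Conjugation of functions corresponds to the involution
\[ g \mapsto g^{*}, \qquad g^{*}(z,w) = g^{\vee}(w,z). \]
If $g \in R$ converges and $g(z,\bar{z}) = o(|z|^{r})$, then $g \in \M^{r+1}$. The vector field $X$ acts on $R$ through the variables $z$, and its conjugate acts as $\bar{X} = \sum P_{i}^{\vee}(w)\,\dr/\dr w_{i}$. We identify a vector field with the column of its coefficients. Congruences between vectors are read coefficient by coefficient.

\begin{lem}
\label{lem-division}
There is an integer $\kappa = \kappa(Y)$ with the following property. If $v \in R^{n}$ and $v \wedge Y \equiv 0 \pmod{\M^{r}}$, where $r \geq \kappa$, then
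\[ v \equiv aY \pmod{\M^{r-\kappa}} \quad \text{for some } a \in R. \]
If $v \wedge Y = 0$, then $v = aY$. When $n=2$, we can take $\kappa = \mu(\G)$.
\end{lem}
\begin{proof}
The $Q_{i}$ form a regular sequence of length $n \geq 2$ in $R$. By exactness of the Koszul complex, the kernel of $v \mapsto v \wedge Y$ is $R\,Y$. The Artin--Rees lemma, applied to the image of this map, gives $\kappa$ such that $v \wedge Y = u \wedge Y$ for some $u \in \M^{r-\kappa}R^{n}$. Then $v-u \in R\,Y$.

Suppose that $n=2$ and put $\mu = \mu(\G)$. Write $v \wedge Y = \sum_{\gamma} e_{\gamma}(z)w^{\gamma}$. Each $e_{\gamma}$ lies in $(Q_{1},Q_{2})$ and has order at least $r-|\gamma|$. Since $\m^{\mu} \subset (Q_{1},Q_{2})$, it is a combination of $Q_{1}$ and $Q_{2}$ with coefficients of order at least $r-|\gamma|-\mu$. This gives $u$ with $\kappa=\mu$.
\end{proof}

The lemma remains true, with the same $\kappa$, if an automorphism of $R$ is applied to the coefficients of $Y$.

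\section{Complexification and formal equivalence}
\label{section-theoremA}

Let $\Phi$ be a $C^{k}$ equivalence from $\F$ to $\G$, and let $\varphi \in R^{n}$ be its Taylor polynomial of degree $k$, or its Taylor series if $k = \infty$. Since $D\Phi(0)$ is invertible, substitution by $\Psi = (\varphi,\varphi^{*})$ is an automorphism of $R$. Fix $\kappa$ for which Lemma \ref{lem-division} holds for both $X$ and $Y$, and put
\[ N = k+2-\kappa. \]
When $k=\infty$, congruences modulo $\M^{N}$ or $\m^{N}$ are to be read as equalities.

\begin{prop}
\label{prop-jets}
Suppose that $N > \mu$. Then $D\Phi(0)$ is $\C$-linear or $\C$-antilinear. In the first case, $\alpha(z) = \varphi(z,0)$ is invertible and there is a unit $a_{0} \in \C[[z]]$ such that
\begin{equation}
\label{eq-jets}
D\alpha \cdot X \equiv a_{0}\,(Y \circ \alpha) \pmod{\m^{N}}.
\end{equation}
\end{prop}
\begin{proof}
For $t \in \C$, the differential of $\Phi$ sends $tX$ to $t\,X\Phi + \bar{t}\,\bar{X}\Phi$, and this vector is tangent to $\G$. Hence
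\[ X\Phi \wedge Y(\Phi) = 0 \qquad \text{and} \qquad \bar{X}\Phi \wedge Y(\Phi) = 0. \]
All the factors are $O(|z|)$, and each changes by $o(|z|^{k})$ when $\Phi$ is replaced by its Taylor polynomial of degree $k$. Thus $X\varphi \wedge Y(\varphi)$ and $\bar{X}\varphi \wedge Y(\varphi)$ belong to $\M^{k+2}$, and they vanish if $k=\infty$. By Lemma \ref{lem-division}, there are $a,c \in R$ such that
\begin{equation}
\label{eq-ac}
X\varphi \equiv a\,Y(\varphi), \qquad \bar{X}\varphi \equiv c\,Y(\varphi) \pmod{\M^{N}}.
\end{equation}
The involution turns the second congruence into $X\varphi^{*} \equiv c^{*}\,Y(\varphi)^{*}$.

Consider the ideals
\[ I = (P_{1}(z),\ldots,P_{n}(z)) \qquad \text{and} \qquad K = (Q_{1}(\varphi),\ldots,Q_{n}(\varphi)) \]
of $R$, along with their conjugates $I^{*}$ and $K^{*}$. The vector $(X\varphi, X\varphi^{*})$ is the image of $(X,0)$ by the invertible matrix $D\Psi$, so its coefficients generate $I$. It follows that
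\begin{equation}
\label{eq-ideals}
I \subset a\,K + c^{*}K^{*} + \M^{N}.
\end{equation}
By \eqref{eq-loj}, both $\nu(\F)$ and $\nu(\G)$ are less than $N$. Comparing orders in \eqref{eq-ideals}, we get $\nu(\F) \geq \nu(\G)$. The same argument for $\Phi^{-1}$ gives the opposite inequality. If $a$ and $c$ were both in $\M$, then \eqref{eq-ideals} would give $\nu(\F) \geq \nu(\G)+1$. Therefore, $a$ or $c$ is a unit.

Suppose that $a$ is a unit. The coefficients of $X\varphi$ lie in $I$, so \eqref{eq-ac} gives $K \subset I + \M^{N}$. We have $\varphi_{i}^{\mu} \in K$ for every $i$, because $z_{i}^{\mu} \in (Q_{1},\ldots,Q_{n})$. Setting $z=0$, we find that $\varphi_{i}(0,w)^{\mu}$ has order at least $N > \mu$. Hence $\varphi(0,w)$ has no linear term, which means that $D\Phi(0)$ is $\C$-linear.

If $c$ is a unit, we get $K \subset I^{*} + \M^{N}$ in the same way. Setting $w=0$, we conclude that $D\Phi(0)$ is $\C$-antilinear.

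The two conclusions exclude each other. So, when $D\Phi(0)$ is $\C$-linear, $a$ is a unit and $D\alpha(0) = D\Phi(0)$ is invertible. Since $X$ involves only the variables $z$, we can set $w=0$ in the first congruence of \eqref{eq-ac}. This gives \eqref{eq-jets}, with $a_{0}(z) = a(z,0)$.
\end{proof}

If $D\Phi(0)$ is antilinear, then $\Phi \circ J$ is an equivalence from $\F^{\vee}$ to $\G$ whose differential at the origin is $\C$-linear. Thus, \emph{after replacing $\F$ by $\F^{\vee}$ if necessary, we can always assume that we are in the first case}. When $n=2$, we take $\kappa = \mu$, and the proposition applies as soon as $k \geq 2\mu-1$.

We can now state the main result of this section:

\begin{teorA}
Let $\F$ and $\G$ be defined by germs of holomorphic vector fields with isolated singularities at $(\C^{n},0)$, where $n \geq 2$. If they are $C^{\infty}$ equivalent, then $\G$ is formally equivalent to $\F$ or to $\F^{\vee}$. If the equivalence is real analytic, then $\G$ is holomorphically equivalent to $\F$ or to $\F^{\vee}$.
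\end{teorA}
\begin{proof}
Apply Proposition \ref{prop-jets} with $k=\infty$. If $\Phi$ is real analytic, then $\varphi$ converges, and so does $\alpha$.
\end{proof}

For invariants that depend on a finite jet, finite smoothness is enough. The next result removes the second type hypothesis from the equisingularity theorem of \cite{MR19}.

\begin{cor}
\label{cor-equisingular}
For every germ $\F$ at $(\C^{2},0)$ there is an integer $k_{0}$ such that any foliation $\G$ that is $C^{k_{0}}$ equivalent to $\F$ is equisingular to $\F$. Moreover, up to replacing $\F$ by $\F^{\vee}$, corresponding singularities in the two reductions have the same eigenvalue ratio. Corresponding saddle-nodes have the same weak index, and one is tangent if and only if the other is.
\end{cor}
\begin{proof}
Suppose that $\tilde{X} \equiv X \pmod{\m^{r}}$, with $r > \nu(\F)+1$. After one blow-up, the two strict transforms have local generators that agree modulo the power $r-\nu(\F)-1$ of the ideal of the divisor. Iterating, we see that for $r$ large the blow-ups of $\sigma$ produce, at each stage, generators that agree to any prescribed order along the divisor. The choice of the centers, and all the data in the statement, depend only on finite jets of these generators. So there is $r_{0}$ such that, for $r \geq r_{0}$, the map $\sigma$ is also the reduction of $\tilde{X}$, with the same data.

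The same $r_{0}$ works for $\F^{\vee}$, which is equisingular to $\F$. Choose $k_{0}$ with $k_{0}+2-\mu \geq \max\{r_{0},\mu+1\}$. By Proposition \ref{prop-jets}, we can take $\tilde{X} = a_{0}\,\alpha^{*}Y$, where $\alpha$ and $a_{0}$ are polynomials. This vector field defines a foliation holomorphically equivalent to $\G$.
\end{proof}

Recall that the \emph{Baum--Bott index} of $\F$ at $0 \in \C^{2}$ is the Grothendieck residue
\[ \BB(\F) = {\rm Res}_{0}\, \frac{({\rm div}\, X)^{2}\, dz_{1} \wedge dz_{2}}{P_{1}\,P_{2}}. \]
It depends neither on the coordinates nor on the generator $X$.

\begin{cor}
\label{cor-BB}
If two germs $\F$ and $\G$ at $(\C^{2},0)$ are $C^{3\mu-2}$ equivalent, then $\BB(\G)$ is equal to $\BB(\F)$ or to its conjugate.
\end{cor}
\begin{proof}
Here $N = 2\mu$. After the usual replacement, $\tilde{X} = a_{0}\,\alpha^{*}Y$ satisfies $\tilde{X} \equiv X \pmod{\m^{2\mu}}$. Thus $\tilde{X} = ({\rm Id}+E)X$, where the entries of $E$ lie in $\m^{\mu} \subset (P_{1},P_{2})$. The coefficients of $X$ and of $\tilde{X}$ then generate the same ideal. Modulo this ideal, $\det({\rm Id}+E) \equiv 1$ and ${\rm div}\,\tilde{X} \equiv {\rm div}\,X$. The transformation law for residues gives $\BB(\G) = \BB(\F)$.
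\end{proof}

\section{Transversal dilatation and first integrals}
\label{section-dilatation}

From now on $n=2$. Let $\omega = P_{1}dz_{2} - P_{2}dz_{1}$ and $\eta = Q_{1}dz_{2} - Q_{2}dz_{1}$ be the $1$-forms dual to $X$ and $Y$. A \emph{continuous first integral} of $\F$ is a germ of continuous real function at $(\C^{2},0)$ that is locally constant along the leaves.

Let $\Phi$ be a $C^{1}$ equivalence from $\F$ to $\G$. The form $\Phi^{*}\eta$ vanishes on the leaves of $\F$. Hence, outside the origin,
\[ \Phi^{*}\eta = A\,\omega + B\,\bar{\omega} \]
for some continuous functions $A$ and $B$. The \emph{transversal dilatation} of $\Phi$ is
\[ \delta = \frac{|B|}{|A|+|B|}. \]
We say that $\Phi$ is \emph{transversely holomorphic} if $\delta \equiv 0$. Since $B\bar{\omega}$ is the $(0,1)$-part of $\Phi^{*}\eta$, this amounts to
\begin{equation}
\label{eq-transv-holo}
\frac{\dr \Phi}{\dr \bar{z}_{j}} \wedge Y(\Phi) = 0, \qquad j=1,2.
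\end{equation}

\begin{lem}
\label{lem-dilatation}
The function $\delta$ does not depend on the choice of $\omega$ and $\eta$. It is locally constant along the leaves and never takes the value $1/2$. At the origin, it tends to $0$ if $D\Phi(0)$ is $\C$-linear, and to $1$ if $D\Phi(0)$ is $\C$-antilinear.
\end{lem}
\begin{proof}
In flow boxes, write $\omega = g\,ds$ and $\eta = g'\,ds'$, with $g$ and $g'$ nowhere zero. Then $s' \circ \Phi = f(s)$ for a local $C^{1}$ diffeomorphism $f$, and
\[ \delta = \frac{|f_{\bar{s}}|}{|f_{s}|+|f_{\bar{s}}|}. \]
This is a function of $s$ alone, and $|f_{s}| \neq |f_{\bar{s}}|$. The first three assertions follow.

As $D\Phi$ has bounded inverse near the origin, there are constants $C_{1},C_{2}>0$ such that
\[ (|A|+|B|)\,|\omega| \geq C_{1}\,|\eta \circ \Phi| \qquad \text{and} \qquad |B|\,|\omega| \leq C_{2}\,|\eta \circ \Phi|\,\|\db\Phi\|. \]
Thus $\delta = O(\|\db\Phi\|)$. In the same way, $1-\delta = O(\|\dr\Phi\|)$.
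\end{proof}

So $\delta$ extends to a continuous first integral whenever Proposition \ref{prop-jets} applies. The following criterion shows that such functions are usually constant. Its proof uses the saturation argument of Mattei and Moussu \cite{MM80}.

\begin{prop}
\label{prop-first-integral}
Suppose that the reduction of singularities of $\F$ has at least one of the following:
\begin{enumerate}[label=\roman*)]
\item a dicritical component;
\item a saddle-node, or a singularity whose eigenvalue ratio is not in $\R_{<0}$;
\item an invariant component whose holonomy group has an element that is not formally conjugate to a rotation.
\end{enumerate}
Then every continuous first integral of $\F$ is constant.
\end{prop}
\begin{proof}
Let $u$ be a continuous first integral with $u(0)=0$. Then $u \circ \sigma$ vanishes on $\D$. Let $Z \subset \D$ be the open set of points near which $u \circ \sigma$ vanishes identically. We must show that $Z = \D$.

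Every dicritical component lies in $Z$, since the plaques near any of its points meet $\D$.

Every singularity $q$ as in (ii) lies in $Z$. If the eigenvalues are non-zero, we multiply the local generator by a constant so that both have negative real part. All real trajectories near $q$ then converge to $q$. If $q$ is a saddle-node, we use \eqref{eq-dulac}, for which $\xi = -1/(px^{p})$ satisfies $d\xi/dt = 1$. Take a point $(x_{0},y_{0})$ near $q$ with $x_{0} \neq 0$, and let $\xi_{0}$ be the corresponding value of $\xi$. One of the two numbers $e = \exp(\pm 2\pi i/3)$ makes an angle of at most $2\pi/3$ with $\xi_{0}$. Follow the leaf along $t = re$, for $r \geq 0$. Then $|\xi| \geq |\xi_{0}|/2$, so that $|x| \leq 2|x_{0}|$ and $x \to 0$. Moreover,
\[ \frac{d|y|}{dr} \leq -\frac{1}{2}|y| + C|x|, \]
so $y$ stays small and tends to $0$. Thus $u \circ \sigma$ vanishes at $(x_{0},y_{0})$, and by continuity it vanishes near $q$.

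Next, let $D$ be an invariant component that meets $Z$. We claim that $D \subset Z$. The complement $D^{\circ}$ of the singularities in $D$ is a leaf. Using flow boxes, we see that $Z \cap D^{\circ}$ is open and closed in $D^{\circ}$, so $D^{\circ} \subset Z$. It remains to consider a singularity $q \in D$ with negative eigenvalue ratio. In suitable coordinates, $D = \{y=0\}$ and the foliation is defined on a closed bidisc $\{|x|,|y| \leq \epsilon\}$ by
\[ x\frac{\dr}{\dr x} + y\,b(x,y)\frac{\dr}{\dr y}, \qquad {\rm Re}\, b < 0. \]
The real flow carries each point with $x \neq 0$ to $\{|x|=\epsilon\}$ without increasing $|y|$. The circle $\{|x|=\epsilon,\ y=0\}$ is a compact subset of $Z$. Hence $q \in Z$, proving the claim.

Since $\D$ is connected, it is now enough to check that $Z$ is not empty. This is done in cases (i) and (ii). In case (iii), the holonomy map $f$ either satisfies $|f'(0)| \neq 1$, or has a non-trivial iterate tangent to the identity. In the first situation, and in the second by the Leau--Fatou flower theorem, every point near $0$ converges to $0$ under the iterates of $f$ or of $f^{-1}$. So $u \circ \sigma$ vanishes on a small transversal, whose center belongs to $Z$.
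\end{proof}

\section{The Milnor number and holomorphic equivalence}
\label{section-theoremB}

We now show that a sufficiently smooth, transversely holomorphic equivalence becomes holomorphic after sliding along the leaves. We denote by $\exp(tY)$ the local flow of $Y$.

\begin{prop}
\label{prop-sliding}
Let $\Phi$ be a transversely holomorphic $C^{2\mu}$ equivalence from $\F$ to $\G$. Then there is a germ of continuous complex function $\tau$, with $\tau(0)=0$, such that
\[ H(z) = \exp(\tau(z)Y)(\Phi(z)) \]
is a holomorphic equivalence from $\F$ to $\G$.
\end{prop}
\begin{proof}
Put $k = 2\mu$. By Proposition \ref{prop-jets} and Lemma \ref{lem-dilatation}, $D\Phi(0)$ is $\C$-linear. By \eqref{eq-transv-holo}, outside the origin we can write
\begin{equation}
\label{eq-beta}
\db\Phi = Y(\Phi)\,\beta, \qquad \beta = \beta_{1}\,d\bar{z}_{1} + \beta_{2}\,d\bar{z}_{2},
\end{equation}
where $\beta$ is a scalar form of class $C^{1}$.

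We first prove that $\beta$ extends continuously to the origin. Replacing $\Phi$ by its Taylor polynomial $\varphi$ changes the left side of \eqref{eq-transv-holo} by $o(|z|^{k})$. Hence
\[ \frac{\dr\varphi}{\dr w_{j}} \wedge Y(\varphi) \in \M^{k+1}. \]
Lemma \ref{lem-division} gives $b_{j} \in R$, which we can take to be a polynomial, such that
\[ \frac{\dr\varphi}{\dr w_{j}} \equiv b_{j}\,Y(\varphi) \pmod{\M^{k+1-\mu}}. \]
Going back to $\Phi$, we obtain
\[ \bigl(\beta_{j}(z) - b_{j}(z,\bar{z})\bigr)\,Y(\Phi(z)) = O(|z|^{k+1-\mu}) + o(|z|^{k-1}) = o(|z|^{\mu}). \]
By \eqref{eq-loj} applied to $Y$, the function $\beta_{j}$ tends to $b_{j}(0)$ at the origin.

Next, $\beta$ is $\db$-closed. Indeed, applying $\db$ to \eqref{eq-beta} and using that $Y$ is holomorphic, we get
\[ 0 = Y(\Phi)\,\db\beta + DY(\Phi)\,Y(\Phi)\;\beta \wedge \beta = Y(\Phi)\,\db\beta \]
outside the origin. As $\beta$ is bounded, the equation $\db\beta = 0$ holds across the origin in the sense of currents.

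By the Dolbeault lemma, there is a distribution $\tau$ on a small ball with $\db\tau = -\beta$. It satisfies $\Delta\tau = -4\sum_{j} \dr\beta_{j}/\dr z_{j}$. By elliptic regularity, $\tau$ is continuous, and it is of class $C^{1}$ outside the origin. Subtracting a constant, we assume that $\tau(0)=0$. Then $H$ is defined and continuous near the origin.

The flow of $Y$ is holomorphic in the point and in the time, and it preserves $Y$. The chain rule and \eqref{eq-beta} therefore give, outside the origin,
\[ \db H = Y(H)\,(\beta + \db\tau) = 0. \]
So $H$ is holomorphic near the origin. We have $H - \Phi = O(|\tau|\,|z|) = o(|z|)$, and hence $DH(0) = D\Phi(0)$ is invertible. Finally, $X\Phi$ is a multiple of $Y(\Phi)$, so the chain rule shows that $XH$ is a multiple of $Y(H)$. Since both vector fields have isolated zeros, the factor extends to a holomorphic unit. Thus $H$ is a holomorphic equivalence.
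\end{proof}

\begin{teorB}
Let $\F$ and $\G$ be germs of singular holomorphic foliations at $(\C^{2},0)$. Suppose that every continuous first integral of $\F$ is constant. If $\F$ and $\G$ are $C^{2\mu}$ equivalent, then $\G$ is holomorphically equivalent to $\F$ or to $\F^{\vee}$.
\end{teorB}
\begin{proof}
The hypothesis on first integrals holds for $\F^{\vee}$ as well. By Proposition \ref{prop-jets}, we can therefore assume that the equivalence $\Phi$ has $\C$-linear differential at the origin. By Lemma \ref{lem-dilatation}, its transversal dilatation is a continuous first integral that vanishes at the origin. So $\Phi$ is transversely holomorphic, and Proposition \ref{prop-sliding} applies.
\end{proof}

Combining this with Proposition \ref{prop-first-integral}, we get:

\begin{cor}
Suppose that the reduction of singularities of $\F$ has a dicritical component or a saddle-node. Then every foliation $C^{2\mu}$ equivalent to $\F$ is holomorphically equivalent to $\F$ or to $\F^{\vee}$.
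\end{cor}

On the projective plane, no hypothesis on the foliations is needed.

\begin{cor}
\label{cor-projective}
Let $\Phi$ be a $C^{k}$ diffeomorphism of $\Pe^{2}_{\C}$ sending the leaves and the singularities of a holomorphic foliation $\F$ to those of a holomorphic foliation $\G$. Suppose that $k$ is at least twice the Milnor number of each singularity of $\F$. Then, up to replacing $\F$ by $\F^{\vee}$ and $\Phi$ by $\Phi \circ J$, the map $\Phi$ is transversely holomorphic, and the germs of $\F$ and $\G$ at corresponding singularities are holomorphically equivalent.
\end{cor}
\begin{proof}
The dilatation $\delta$ is defined on the connected set $\Pe^{2}_{\C} \setminus {\rm Sing}(\F)$ and omits the value $1/2$. After the replacement, we can assume that $\delta < 1/2$. By Proposition \ref{prop-jets} and Lemma \ref{lem-dilatation}, $\delta$ then extends continuously by $0$ to ${\rm Sing}(\F)$, which is not empty.

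Suppose that $\delta \not\equiv 0$. Two of its positive level sets give disjoint non-empty compact sets $K_{1}$ and $K_{2}$, which are unions of leaves and contain no singularities. This is impossible, as is known from the theory of minimal sets \cite{CLS88}. We recall the reason. In flow boxes, $\Pe^{2}_{\C} \setminus K_{1}$ is a product of plane open sets, so it is locally Stein. By \cite{Tak64}, it carries a strictly plurisubharmonic function. This function attains its maximum over $K_{2}$ at a point of some leaf, contradicting the maximum principle.

Hence $\Phi$ is transversely holomorphic, and Proposition \ref{prop-sliding} applies at each singularity.
\end{proof}

We finish by showing that the degree of smoothness in Theorem B has to grow with $\mu$. The construction uses the vector field of T.-C. Kuo \cite{Kuo69}.

\begin{example}
\label{ex-sharp}
{\rm
Fix $m \geq 5$ and let $f_{t} = x^{m} + y^{m} + t\,x^{m-2}y^{m-2}$. We have $f_{t} = g_{1} \cdots g_{m}$, where
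\[ g_{i} = y - \zeta_{i}x + O(x^{m-3}), \qquad \zeta_{i}^{m} = -1, \]
depends holomorphically on $t$ near $[0,1]$. Choose $\lambda_{1},\ldots,\lambda_{m} \in \C$ with sum $1$, none of them real. In the variables $(x,y,t)$, consider the integrable holomorphic form
\[ \Omega = f_{t} \sum_{i=1}^{m} \lambda_{i}\frac{dg_{i}}{g_{i}} = p_{t}\,dx + q_{t}\,dy + h_{t}\,dt. \]
Let $\F_{t}$ be defined by $p_{t}\,dx + q_{t}\,dy$. The initial part of this form is independent of $t$, has degree $m-1$ and has an isolated zero. So $\mu(\F_{t}) = (m-1)^{2}$. One blow-up reduces $\F_{t}$, producing $m$ singularities with non-real eigenvalue ratios. Hence the formal separatrices of $\F_{t}$ are the branches of $f_{t}=0$. By Proposition \ref{prop-first-integral}, every continuous first integral of $\F_{t}$ is constant.

The function $h_{t}$ has order at least $2m-4$ in $z=(x,y)$. Consider
\[ V_{t} = -\frac{h_{t}}{|p_{t}|^{2}+|q_{t}|^{2}} \left( \bar{p}_{t}\frac{\dr}{\dr x} + \bar{q}_{t}\frac{\dr}{\dr y} \right). \]
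Its derivatives of order $j$ are $O(|z|^{m-3-j})$, so $V_{t}$ is of class $C^{m-4}$. Since $\Omega(\dr/\dr t + V_{t}) = 0$, integrating $V_{t}$ for $t \in [0,1]$ gives a $C^{m-4}$ equivalence from $\F_{0}$ to $\F_{1}$.

On the other hand, $f_{0}$ belongs to its Jacobian ideal, while $f_{1}$ does not. Indeed,
\[ m f_{1} - x\frac{\dr f_{1}}{\dr x} - y\frac{\dr f_{1}}{\dr y} = (4-m)\,x^{m-2}y^{m-2}, \]
and this monomial is not in $(x^{m-1},y^{m-1})$, the ideal of initial forms of the Jacobian ideal of $f_{1}$. The curves $f_{0}=0$ and $f_{1}=0$ thus have different Tjurina numbers. Therefore $\F_{1}$ is formally equivalent neither to $\F_{0}$ nor to $\F_{0}^{\vee}$, although it is $C^{\sqrt{\mu}-3}$ equivalent to $\F_{0}$.
}\end{example}

\end{document}
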